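\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hh}{\operatorname{h}}
\newcommand{\hhat}{\hat{\operatorname{h}}}
\newcommand{\hF}{\operatorname{h}_{\mathrm{Fal}}}
\newcommand{\dd}{\operatorname{d}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

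\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{remark}[df]{Remark}
\newtheorem{assumption}[df]{Assumption}
\theoremstyle{plain}
\newtheorem{proposition}[df]{Proposition}
\newtheorem{lemma}[df]{Lemma}
\newtheorem{theorem}[df]{Theorem}

\title[Small heights in totally degenerate families]{A tropical approach to small N\'eron-Tate heights in totally degenerate families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhang conjectured that a non-torsion section of a simple abelian scheme of relative dimension at least two, over a curve over $\Qbar$, has only finitely many specialisations of small N\'eron-Tate height. We prove this, in every such dimension, when the family has a totally degenerate fibre on which the coordinates of the section are not all algebraic units. Under the same hypothesis we obtain the relative Bogomolov conjecture for curves. The proof combines a rational osculating hyperplane to the tropicalised section with a zero estimate that takes account of heights. We work out an example in a pencil of hyperelliptic curves of each genus $g\ge2$.
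\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Previous work on small N\'eron-Tate heights in families}

Let $S$ be a smooth connected curve over $\Qbar$, let $\cA\to S$ be an abelian scheme, and let $P$ be a section. A symmetric relatively ample line bundle gives a N\'eron-Tate height $\hhat$ on every fibre. We say that $P$ has a \emph{height gap} if there is an $\epsilon>0$ for which the set
\[
\{t\in S(\Qbar) : \hhat(P(t))\le\epsilon\}
\]
is finite. This does not depend on the line bundle.

A section of a non-isotrivial elliptic scheme has infinitely many torsion values, so it has no height gap. Zhang \cite{ZhaICM} conjectured in 1998 that every non-torsion section has a height gap when the generic fibre is geometrically simple of dimension at least two. The relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite{DGH} predicts, for curves, that it is enough for the Zariski closure of $\Z P$ in the generic fibre to have dimension at least two.

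For a constant family this is the Bogomolov conjecture, proved by Ullmo \cite{Ull} and Zhang \cite{Zha}. DeMarco and Mavraki \cite{DM} proved it for products of elliptic schemes, and K\"uhne \cite{Kuh} treated such products over bases of any dimension. These two papers compare the equidistribution measures coming from the different factors, and nothing of the kind is available if the generic fibre has Picard number one. The weaker statement that $P(t)$ is torsion for only finitely many $t$ is a theorem of Masser and Zannier \cite{MZ}, extended to higher dimension by Gao and Habegger \cite{GH}. We know of no height gap in the literature for a non-isotrivial family whose geometric generic fibre has endomorphism ring $\Z$.

\subsection{The main result}

Write $\bar S$ for the smooth completion of $S$. We say that $\cA$ is \emph{totally degenerate} at $s_0\in\bar S$ if the identity component of the fibre at $s_0$ of its N\'eron model is a torus. Some positive multiple of $P$ then specialises to a point of $\Gm^g(\Qbar)$. We call $P$ a \emph{unit at $s_0$} if all the coordinates of this point are algebraic units. The choices of the multiple and of the coordinates make no difference.

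\begin{theorem}\label{thm:main}
Suppose that $\cA$ is totally degenerate at a point $s_0\in \bar S$, and that $P$ is not a unit at $s_0$. If the Zariski closure of $\Z P$ in the generic fibre has dimension at least two, then $P$ has a height gap.
\end{theorem}

We deduce this from Theorem \ref{thm:annulus}, which asks only for total degeneration over a $p$-adic annulus, and so does not require $\cA$ to have a degenerate fibre over $\Qbar$.

\subsection{Relation to na\"ive heights}

For a hyperelliptic Jacobian, Holmes \cite{Hol} bounds the N\'eron-Tate height from below by a na\"ive height minus a computable constant, and so determines the points of bounded N\'eron-Tate height over a fixed field. Laga and Thorne \cite{LT} make the dependence of such a constant on the curve explicit. Applied to a family, bounds of this type can only help when $t$ has large height, and the same is true of Silverman's limit formula \cite{Sil}. Over $\Qbar$ this leaves infinitely many parameters of bounded height and unbounded degree, which no search can exhaust. Theorem \ref{thm:main} deals with these. We apply it to pencils of hyperelliptic curves in Section \ref{sec:example}.

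\subsection{The scope of the result}

\subsubsection{The unit condition}
Suppose that everything is defined over $\Q$ or an imaginary quadratic field, and that the torus is split. Then the condition on $P$ at $s_0$ says only that its specialisation has infinite order. Over other fields it is a further restriction.

\subsubsection{Some open problems}
We do not prove Zhang's conjecture in full, and we do not compute $\epsilon$. The following are outside the reach of the argument given here:
\begin{itemize}
\item sections which are units at $s_0$. One would want to work at an Archimedean place, but there the hyperplane of Lemma \ref{lem:osculate} need not be rational;
\item families without total degeneration, and bases of higher dimension.
\end{itemize}

\subsection{Related methods}

Our argument has the usual shape of a transcendence proof. Such methods were applied to the Bogomolov conjecture by David and Philippon \cite{DP}, and the use of tropical geometry at a totally degenerate place goes back to Gubler \cite{Gub}. Lower bounds for heights coming from a failure of equidistribution on a skeleton appear in the work of Hindry and Silverman \cite{HS}, of Looper and Yap \cite{LY}, and of Gao and Gu \cite{GG}. Those papers concern points of bounded degree; the last of them also estimates jets of an auxiliary section which is small on part of the skeleton. We rely on Yuan and Zhang's theory of adelic line bundles \cite{YZ} and on Bost's slope estimates \cite{Bos}. The zero estimate in Section \ref{sec:zero} follows the pattern of those of Philippon \cite{Phi} and Faltings \cite{Fal91}.

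\section{Outline}

Suppose that the heights $\hhat(P(t_i))$ tend to zero. Choose a finite place $\nu$ at which some coordinate of $P(s_0)$ is not a unit. Over a $\nu$-adic annulus near $s_0$, the section $P$ tropicalises to a path $\beta(y)$ in $\R^g/\Z^g$, where $y$ is the valuation of a local parameter. By equidistribution, a proportion $\gg\rho$ of the conjugates of $t_i$ have $y$ within $\rho$ of a given rational number $y_0$.

The entries of $\beta$ are rational functions with \emph{rational} coefficients. Hence $\beta$ has contact of order $g$ at $y_0$ with a rational hyperplane, and for $\abs{y-y_0}\le\rho$ about $\rho^{-g}$ multiples of $\beta(y)$ stay in one thin strip of the torus. In Sections \ref{sec:local} and \ref{sec:global} we construct a theta function of degree $D$ which is unusually small on that strip. The product formula forces it to vanish to order nearly $\rho D$ along each of these multiples of $P$.

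On a single fibre this falls just short of a contradiction, since $\rho^{-g}(\rho D)^g=D^g$. However, the section $mP$ is a curve of degree about $m^2$ in the total space. In Section \ref{sec:zero} we count the zeros with these degrees, and in Section \ref{sec:gap} we find that there are too many as soon as $g\ge2$.

\subsection{Setup and notation}

For a place $w$ of a number field $K'$, the absolute value $\abs{-}_w$ extends a standard one on $\Q$, and $n_w=[K'_w:\Q_w]/[K':\Q]$.

\begin{assumption}\label{ass}
Until we return to Theorem \ref{thm:main} in Section \ref{sec:cusp}, we fix a smooth geometrically connected curve $S$ over a number field $K$, and an abelian scheme $\pi\colon\cA\to S$ of relative dimension $g\ge2$ with a principal polarisation $\phi$. We write $A$ for the generic fibre over $F=\Qbar(S)$. We fix a section $P$ such that $\Z P$ is Zariski dense in $A$.
\end{assumption}

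Let $\mathcal P$ be the Poincar\'e bundle, and set $L=(1,\phi)^*\mathcal P^{\otimes2}$. This is a symmetric, rigidified and relatively very ample line bundle which induces $4\phi$. All N\'eron-Tate heights are taken with respect to $L$. We put
\[
M=P^*L,\qquad H_\delta=L\otimes\pi^*M^{\delta}\quad(\delta\in\Z_{\ge1}).
\]
At every place of a number field or of $F$, the bundle $L$ carries its canonical metric, which is the unique continuous metric making $[2]^*L\cong L^{4}$ an isometry. The bundles $M$ and $H_\delta$ carry the induced metrics.

\begin{df}
The places of $F$ are the points $p\in\bar S(\Qbar)$, with $\abs{-}_p=e^{-\ord_p}$. We write $\dd(P)$ for the N\'eron-Tate height of $P$ over $F$. The \emph{geometric height} of a non-zero $f\in H^0(A,L^D)$ is
\[
\hgt(f)=\sum_p\log\sup\norm{f}_p .
\]
It is unchanged when $f$ is multiplied by an element of $F^\times$.
\end{df}

The constants $c_i$ and $C_i$ are positive. They, and all implied constants, may depend on the fixed data, but never on the parameters $\rho$, $\delta$, $\theta$, $D$, $N$, $R$ and $T$ introduced below.

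\section{Non-Archimedean results}\label{sec:local}

\subsection{Defining Tate annuli}

Let $\nu$ be a finite place of $K$, with ring of integers $\cO_\nu\subset K_\nu$ and uniformiser $\varpi$. We normalise the valuation by $\val\varpi=1$, and we write $\val\norm{f}$ for $\log\norm{f}/\log\abs{\varpi}$.

\begin{df}\label{df:tate}
A \emph{Tate annulus} at $\nu$ is an open subspace $U\subset S_{K_\nu}^{\an}$, identified with $\{s:\val s\in I\}$ for a non-empty bounded open interval $I$, together with the following data.
\begin{enumerate}
\item A symmetric matrix $(q_{ij})$ of invertible analytic functions on $U$ such that $(\val q_{ij})$ is everywhere positive definite, and an isomorphism of analytic groups
\[
\cA|_U\cong(\Gm^g\times U)/\{q^n:n\in\Z^g\},\qquad q^n=\Bigl(\prod\nolimits_jq_{ij}^{n_j}\Bigr)_i .
\]
\item An identification of the local sections of $L$ with the analytic functions satisfying
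\[
f(s,q^nz)=q(n,n)^{-2}z^{-4n}f(s,z),\qquad q(n,n)=\prod\nolimits_{i,j}q_{ij}^{n_in_j},
\]
under which the rigidification is evaluation at $z=1$.
\item A lift $z_P\colon U\to\Gm^g$ of $P$.
\end{enumerate}
\end{df}

The valuation of an invertible function on $U$ is an affine function of $y=\val s$ with integer coefficients. Hence the same holds for the entries of
\[
\tau(y)=(\val q_{ij})\quad\text{and}\quad x_P(y)=\val z_P .
\]
The \emph{tropicalisation} of $P$ is the path $\beta(y)=\tau(y)^{-1}x_P(y)$. Its entries lie in $\Q(y)$.

\begin{theorem}\label{thm:annulus}
Under Assumption \ref{ass}, suppose that there is a Tate annulus on which $\beta$ is not constant. Then $P$ has a height gap.
\end{theorem}

The proof will be completed in Section \ref{sec:gap}. We now fix such an annulus, and a rational number $y_0\in I$ with $\beta'(y_0)\neq0$.

\subsection{A formula for the canonical metrics}

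To a point $(s,z)$ of $U\times\Gm^g$ we attach the real coordinates
\[
y=\val s,\qquad b=\tau(y)^{-1}\val z .
\]
Multiplying $z$ by $q^n$ replaces $b$ by $b+n$. We write $\abs{b}_y^2=b^T\tau(y)b$ and $\psi(y)=\abs{\beta(y)}_y^2$.

The lift $z_P$ trivialises $M$ on $U$. A section of $H_\delta^D$ over $\cA|_U$ is therefore an analytic function $f$ satisfying
\begin{equation}\label{eq:period}
f(s,q^nz)=q(n,n)^{-2D}z^{-4Dn}f(s,z).
\end{equation}

\begin{lemma}\label{lem:metric}
The trivialising section of $M$ has $\val\norm{1}=2\psi(y)$, and a section $f$ of $H_\delta^D$ has
\begin{equation}\label{eq:metric}
\val\norm{f}=\val f(s,z)+2D\abs{b}_y^2+2D\delta\psi(y).
\end{equation}
Moreover $\psi''(y)=2\abs{\beta'(y)}_y^2$. In particular $\psi''(y_0)>0$.
\end{lemma}

\begin{proof}
For a local section $f$ of $L$, the quantity $\val f+2\abs{b}_y^2$ is invariant under $z\mapsto q^nz$, so it defines a continuous metric on each fibre. The isomorphism $[2]^*L\cong L^4$ sends $f(z)$ to $f(z^2)$, which is an isometry for this metric. So the metric is the canonical one, and the first two statements follow.

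Since $\tau$ and $x_P$ are affine, we have $\psi'=2\beta^Tx_P'-\beta^T\tau'\beta$ and $\psi''=2(x_P'-\tau'\beta)^T\beta'$. Finally, $x_P'-\tau'\beta=\tau\beta'$.
\end{proof}

\subsection{A rational osculating hyperplane}

\begin{lemma}\label{lem:osculate}
There are a non-zero vector $\lambda\in\Z^g$ and a constant $C_0$ such that, for all $y$ near $y_0$ and all integers $m\ge0$,
\[
\dist(\lambda\cdot m\beta(y),\Z)\le C_0\,m\abs{y-y_0}^g .
\]
\end{lemma}

\begin{proof}
The vector $\beta(y_0)$ and all the derivatives of $\beta$ at $y_0$ lie in $\Q^g$. Choose a non-zero rational vector $\lambda$ orthogonal to the $g-1$ vectors $\beta'(y_0),\dots,\beta^{(g-1)}(y_0)$. Scale it so that $\lambda\in\Z^g$ and $\lambda\cdot\beta(y_0)\in\Z$, and apply Taylor's theorem.
\end{proof}

We fix such a $\lambda$. For $\rho,\eta>0$, the \emph{strip} $\Sigma(\rho,\eta)$ is the subset of $\cA|_U$ on which
\[
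\abs{y-y_0}\le\rho\quad\text{and}\quad\dist(\lambda\cdot b,\Z)\le\eta .
\]

\subsection{Sections which are small on a strip}

In the next proposition the gain is quadratic in the width $\eta$, while the cost is cubic.

\begin{proposition}\label{prop:index}
There are constants $c_1$, $C_1$ and $\rho_0$ with the following property. Let $0<\rho\le\rho_0$, let $0<\eta\le1$, let $\delta\ge\rho^{-2}$ and let $D\ge\eta^{-2}$. Let $B$ be the $\cO_\nu$-module of analytic sections of $H_\delta^D$ over $\cA|_U$ of norm at most $1$ everywhere. Then there is a submodule $B'\subset B$ with
\[
\log[B:B']\le C_1\eta^3\rho\,\delta D^{g+2},
\]
such that every $f\in B'$ satisfies $\val\norm{f}\ge c_1\eta^2D$ on $\Sigma(\rho,\eta)$.
\end{proposition}

\begin{proof}
Choose $\rho_0\le1$ such that $[y_0-2\rho_0,y_0+2\rho_0]$ lies in $I$ and $\psi''>0$ there. On this interval, $\psi''$ and the eigenvalues of $\tau$ lie between two positive constants.

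Expand $f\in B$ as a Laurent series $\sum a_{j\ell}s^jz^\ell$, where $j\in\Z$, $\ell\in\Z^g$ and $a_{j\ell}\in K_\nu$. Completing the square, we find that the right hand side of \eqref{eq:metric} for the single term $a_{j\ell}s^jz^\ell$ is
\begin{equation}\label{eq:term}
\val a_{j\ell}+e_{j\ell}(y)+2D\abs{b+\frac{\ell}{4D}}_y^2,
\end{equation}
where
\[
e_{j\ell}(y)=jy-\frac{\ell^T\tau(y)\ell}{8D}+2D\delta\psi(y).
\]
By Cauchy's inequalities, \eqref{eq:term} is non-negative for all $y\in I$ and $b\in\R^g$. Taking $b=-\ell/4D$ shows that $a_{j\ell}$ lies in the fractional ideal
\[
\mathfrak a_{j\ell}=\{a\in K_\nu:\val a+e_{j\ell}(y)\ge0\text{ whenever }\abs{y-y_0}\le2\rho_0\}.
\]

Call $(j,\ell)$ \emph{critical} if both of the following hold:
\begin{enumerate}
\item[(i)] $\dist(\lambda\cdot\ell/4D,\Z)\le2\eta$;
\item[(ii)] $e_{j\ell}'$ has a zero in $[y_0-2\rho,y_0+2\rho]$.
\end{enumerate}
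We claim that, for a suitable $c_1$, the quantity \eqref{eq:term} is at least $c_1\eta^2D$ above the strip whenever $(j,\ell)$ is not critical.

If (i) fails, then $\abs{\lambda\cdot(b+\ell/4D)}\ge\eta$, so the last summand of \eqref{eq:term} is $\gg\eta^2D$. The first two summands have non-negative sum. If (ii) fails, then $e_{j\ell}$ is monotonic on $[y_0-2\rho,y_0+2\rho]$; say it is increasing, the other case being symmetric. Since $e_{j\ell}''=2D\delta\psi''\gg D\delta$, we have for $\abs{y-y_0}\le\rho$ that
\[
\val a_{j\ell}+e_{j\ell}(y)\ \ge\ e_{j\ell}(y)-e_{j\ell}(y-\rho)\ \gg\ D\delta\rho^2\ \ge\ \eta^2D .
\]
This proves the claim.

Next we count the critical pairs with $\ell$ in the box $\{0,\dots,4D-1\}^g$. By varying one coordinate of $\ell$ at which $\lambda$ is non-zero, we see that $O(\eta D^g)$ vectors in the box satisfy (i). For each $\ell$, condition (ii) confines $j$ to an interval of length $O(D\delta\rho)$, and $D\delta\rho\ge1$. So there are $O(\eta\rho\delta D^{g+1})$ such pairs. Let $B'$ consist of those $f\in B$ for which
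\[
a_{j\ell}\in\varpi^{\lceil c_1\eta^2D\rceil}\mathfrak a_{j\ell}
\]
for all of these pairs. The index of $B'$ is bounded as stated.

Let $f\in B'$, and write $f_\ell=\sum_ja_{j\ell}s^jz^\ell$. If $\ell$ is in the box, then the right hand side of \eqref{eq:metric} for $f_\ell$ is at least $c_1\eta^2D$ at every point above the strip. By \eqref{eq:period}, its value for $f_{\ell+4Dn}$ at $(s,z)$ equals its value for $f_\ell$ at $(s,q^nz)$. So the same bound holds for every $\ell\in\Z^g$, and hence for $f$.
\end{proof}

\section{Global results}\label{sec:global}

The goal of this section is the following proposition, whose proof is given in Section \ref{sec:aux}.

\begin{proposition}\label{prop:aux}
Suppose that $\dd(P)>0$ and that $P$ has no height gap. Then there is a constant $c_4$ with the following property. Let $\rho>0$ be a sufficiently small rational number, let $\delta\ge\rho^{-2}$ be an integer, and let $0<\theta\le1/2$ satisfy $\theta\log(1/\theta)\le c_4\rho$. Then for every sufficiently large $D$ there is a non-zero $f\in H^0(A,L^D)$ such that
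\[
\hgt(f)\le\delta D\dd(P)\qquad\text{and}\qquad\ord_{mP}f>\theta D\quad\text{for }0\le m\le c_4\rho^{-g}.
\]
\end{proposition}

Throughout the section we assume that $\dd(P)>0$, and we fix pairwise non-conjugate points $t_i\in S(\Qbar)$ with $\hhat(P(t_i))\to0$.

\subsection{Adelic line bundles}

We use the following results of Yuan and Zhang \cite{YZ}.
\begin{enumerate}
\item[(A)] The canonical metrics make $L$ into a nef adelic line bundle $\overline L$ on $\cA/\Z$ \cite[\S6.1]{YZ}. Hence $\overline M=P^*\overline L$ and $\overline H_\delta=\overline L+\delta\pi^*\overline M$ are nef. The height function of $\overline M$ is $t\mapsto\hhat(P(t))$, and its geometric part $\widetilde M$ has degree $\dd(P)$.
\item[(B)] Let $\overline H$ be a nef adelic line bundle on $\cA/\Z$. The logarithm of the number of effective sections of $D\overline H$ is
\[
\bigl(\overline H^{g+2}/(g+2)!+o(1)\bigr)D^{g+2}
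\]
as $D\to\infty$ \cite[Theorems 5.2.1 and 5.2.2]{YZ}. An effective section has norm at most $1$ on the whole Berkovich space of $\cA$ over $\Z$. This includes the part over the trivial absolute value, and so it includes the places of $F$.
\item[(C)] Since $\overline M$ is nef, $\deg\widetilde M>0$ and the heights of the $t_i$ tend to zero, the fundamental inequality gives $\overline M^2=0$. The Galois orbits of the $t_i$ therefore equidistribute in $S_{K_\nu}^{\an}$ with respect to $c_1(\overline M)_\nu/\dd(P)$ \cite[\S\S5.3--5.4]{YZ}.
\end{enumerate}

\begin{lemma}\label{lem:many}
There is a constant $c_2$ with the following property. Let $\gamma>0$ and $\delta\ge1$, and let $D$ be sufficiently large. Then at least $\exp(c_2\gamma\delta D^{g+2})$ elements of $H^0(\cA,H_\delta^D)$ have norm at most $e^{\gamma D}$ at the Archimedean places of $K$, and norm at most $1$ at the finite places of $K$ and at the places of $F$.
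\end{lemma}

\begin{proof}
Let $\overline\cO(\gamma)$ be the trivial bundle with $\norm{1}=e^{-\gamma}$ at the Archimedean places. It is nef. Intersection numbers of nef bundles are non-negative, so
\[
(\overline H_\delta+\overline\cO(\gamma))^{g+2}\ \ge\ \gamma\,\widetilde H_\delta^{g+1}\ \ge\ \gamma\delta\,\widetilde L^g\cdot\pi^*\widetilde M\ =\ \gamma\delta\deg_L(A)\dd(P).
\]
Now apply (B).
\end{proof}

\begin{lemma}\label{lem:mass}
There is a constant $c_3$ with the following property. Let $0<\rho\le\rho_0$ be rational. Let $W_i$ be the set of places $w\mid\nu$ of $K(t_i)$ at which $t_i$ lies in $U$ and has $\abs{y-y_0}\le\rho$. Then for all sufficiently large $i$ we have
\[
\sum_{w\in W_i}n_w\log\abs{\varpi}^{-1}\ge c_3\rho .
\]
\end{lemma}

\begin{proof}
Let $\chi=\max(0,1-\abs{y-y_0}/\rho)$ on $U$, extended by zero. On $U$, the measure $c_1(\overline M)_\nu$ is the Laplacian of $-\log\norm{1}$. (This is the Poincar\'e-Lelong formula for model metrics, see \cite{CL}, and it passes to limits which are uniform on compact sets.) The Laplacian of $\chi$ is supported on the three points of the skeleton with $y=y_0$ and $y=y_0\pm\rho$. By Lemma \ref{lem:metric} and the symmetry of the Laplacian, $\int\chi\,c_1(\overline M)_\nu$ is a fixed positive multiple of
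\[
\frac{\psi(y_0+\rho)+\psi(y_0-\rho)-2\psi(y_0)}{\rho}\gg\rho .
\]
Since $0\le\chi\le1$, the result follows from (C).
\end{proof}

\subsection{A lower bound for jets}

Let $A'$ be a fibre of $\cA$ over a number field $K'$, chosen large enough that $A'$ is semistable. Write $\hF(A')$ for its Faltings height. Let $\Lambda$ be an adelically normed line over $K'$, with normalised Arakelov degree $\widehat{\deg}\,\Lambda$. Given $f\in H^0(A',L^D)\otimes\Lambda$ and $Q\in A'(K')$, we define numbers $N_w$ as follows. For Archimedean $w$, let $N_w$ be the supremum of $\norm{f}_w$ on $A'$. For finite $w$, let $N_w$ be its supremum on the \emph{residue polydisc} of $Q$, that is, on the translate by $Q$ of the formal group of the N\'eron model.

\begin{lemma}\label{lem:jets}
Suppose that $f$ has order exactly $T$ at $Q$, where $T\le\theta D$ and $0<\theta\le1/2$. Then
\[
-\sum_wn_w\log N_w\le D\hhat(Q)+\widehat{\deg}\,\Lambda+C\theta D\bigl(\max(1,\hF(A'))+\log(1/\theta)\bigr),
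\]
where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the cotangent space at the origin, normed by the N\'eron model at the finite places and by the Riemann form of $L$ at the others. The leading term of $f$ at $Q$ is a non-zero vector
\[
\sigma\in\Sym^T\Omega\otimes L_Q^D\otimes\Lambda .
\]
By estimates of Bost \cite{Bos}, the maximal slope of $\Omega$ is $O(\max(1,\hF(A')))$, and that of $\Sym^T\Omega$ is at most $T(\hat\mu_{\max}(\Omega)+O(1))$. The implied constants depend only on $g$, since $h^0(A',L)=4^g$; see \cite{Gau06} for the first estimate and \cite{Gau08} for the second. Hence
\[
-\sum_wn_w\log\norm{\sigma}_w\le D\hhat(Q)+\widehat{\deg}\,\Lambda+O\bigl(T\max(1,\hF(A'))\bigr).
\]

Let $w$ be finite. Up to a constant, the canonical metric on the translate of $L$ by $Q$ is given on the identity component of the N\'eron model by the cubical extension of that bundle. So $L$ has an analytic frame of constant norm on the residue polydisc of $Q$, and Cauchy's inequality gives $\norm{\sigma}_w\le N_w$.

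Let $w$ be Archimedean. There is an entire function $\vartheta$ on the Lie algebra such that
\[
\norm{f(Q+\exp u)}_w=\abs{\vartheta(u)}e^{-\pi D\norm{u}^2/2}.
\]
Cauchy's inequality on the sphere of radius $\sqrt\theta$ bounds the leading form of $\vartheta$ on the unit sphere by $N_w\theta^{-T/2}e^{\pi\theta D/2}$. The Hermitian norm on $\Sym^T\Omega$ is at most $g^{T/2}$ times the supremum on the unit sphere. So
\[
\log\norm{\sigma}_w\le\log N_w+O(\theta D\log(1/\theta)),
\]
and summing over $w$ gives the result.
\end{proof}

\subsection{The auxiliary section}\label{sec:aux}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
Let $\hh$ be a Weil height of degree one on $\bar S$. By \cite[Theorem B]{Sil}, the ratio $\hhat(P(t))/\hh(t)$ tends to $\dd(P)>0$ as $\hh(t)\to\infty$. So the heights $\hh(t_i)$ are bounded. By the comparison of the Faltings height with a height on the moduli space \cite{Fal83}, the numbers $\hF(\cA_{t_i})$ are bounded above. For these fibres, the last term in Lemma \ref{lem:jets} is therefore at most $C_2D\theta\log(1/\theta)$, with $C_2$ independent of $i$.

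Fix $0<\eta\le1$, independent of $\rho$, so small that $2C_1\eta/c_2\le c_1c_3/2$. Put
\[
\gamma=2C_1\eta^3\rho/c_2\ \le\ \tfrac12c_1c_3\eta^2\rho,\qquad c_4=\min\left(\frac{\eta}{C_0},\frac{c_1c_3\eta^2}{4C_2}\right).
\]
For large $D$, the sections given by Lemma \ref{lem:many} outnumber the cosets of $B'$ in Proposition \ref{prop:index}. The difference of two of them in the same coset is a non-zero $f\in H^0(\cA,H_\delta^D)$ such that:
\begin{itemize}
\item $\norm{f}\le2e^{\gamma D}$ at the Archimedean places;
\item $\norm{f}\le1$ at the finite places of $K$ and at the places of $F$;
\item $\val\norm{f}\ge c_1\eta^2D$ on $\Sigma(\rho,\eta)$.
\end{itemize}
After choosing a basis of the generic fibre of $M^{\delta D}$, we may view $f$ as an element of $H^0(A,L^D)$. The second property then gives $\hgt(f)\le\delta D\dd(P)$.

Let $0\le m\le c_4\rho^{-g}$, and suppose that $T=\ord_{mP}f$ is at most $\theta D$. For all but finitely many $i$, the restriction of $f$ to $\cA_{t_i}$ has order exactly $T$ at $Q=mP(t_i)$. We apply Lemma \ref{lem:jets} over a finite extension of $K(t_i)$, taking for $\Lambda$ the fibre of $M^{\delta D}$ at $t_i$.

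At a place above $W_i$, the residue polydisc of $Q$ consists of the products of $z_P^m$ with points of $\Gm^g$ that reduce to $1$. All these points have $b=m\beta(y)$. By Lemma \ref{lem:osculate} and the choice of $c_4$, they lie in $\Sigma(\rho,\eta)$. Lemma \ref{lem:mass} now gives, for large $i$,
\[
-\sum_wn_w\log N_w\ \ge\ c_1c_3\eta^2\rho D-\gamma D-\log2\ \ge\ \tfrac13c_1c_3\eta^2\rho D,
\]
provided that $D$ is large. On the other hand, Lemma \ref{lem:jets} bounds the left hand side by
\[
(m^2+\delta)D\,\hhat(P(t_i))+\tfrac14c_1c_3\eta^2\rho D .
\]
Letting $i\to\infty$, with $D$ and $f$ fixed, we reach a contradiction.
\end{proof}

\section{A zero estimate with heights}\label{sec:zero}

This section takes place over the function field $F$.

\begin{proposition}\label{prop:zero}
Suppose that $\dd(P)>0$. There is a constant $C_3$ with the following property. Let $D\ge T\ge1$ and $N\ge R\ge1$ be integers. Suppose that a non-zero $f\in H^0(A,L^D)$ satisfies
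\[
\hgt(f)\le R^2D\dd(P)\qquad\text{and}\qquad\ord_{mP}f\ge gT\quad\text{for }0\le m\le gN .
\]
Then at least one of the following inequalities holds:
\[
R\,(T/D)^{g-1}\le C_3,\qquad N^3R^{-2}(T/D)^g\le C_3 .
\]
\end{proposition}

We need two lemmas. The first is a standard form of B\'ezout's inequality.

\begin{lemma}\label{lem:bezout}
Let $X$ be an integral projective variety over an algebraically closed field, and let $\cH$ be ample on $X$. Let $V_1,\dots,V_r$ be distinct irreducible components, all of codimension $c$, of the common zero locus of a set of sections of $\cH^E$. Suppose that $X$ is smooth at the generic point of each $V_i$, and that all the sections vanish to order at least $T$ there. Then
\[
T^c\sum_i\deg_\cH V_i\le E^c\deg_\cH X .
\]
\end{lemma}

\begin{proof}
Intersect $X$ successively with the divisors of $c$ general linear combinations of the sections, discarding at each step the components which contain no $V_i$. Before the last step, no remaining component lies in the common zero locus, so each intersection is proper. The final cycle has degree at most $E^c\deg_\cH X$. It contains each $V_i$ with multiplicity at least $T^c$, by \cite[Corollary 12.4]{Ful}.
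\end{proof}

Let $f$ be as in Proposition \ref{prop:zero}. For $0\le j\le g-1$, let $\cI_j$ be the ideal sheaf on $A$ generated by the derivatives of order at most $jT$ of local equations of the translates $f(x+mP)$ with $0\le m\le jR$.

\begin{lemma}\label{lem:generate}
The sheaf $\cI_j\otimes L^{4D}$ is generated by global sections of geometric height $O(R^2D)$.
\end{lemma}

\begin{proof}
Fix a basis $\vartheta_0,\dots,\vartheta_r$ of $H^0(A,L)$ with $\vartheta_0(0)\neq0$. The theorem of the cube gives an isomorphism
\[
(x+x')^*L\otimes(x-x')^*L\cong L^2\boxtimes L^2
\]
on $A\times A$, which is an isometry for the canonical metrics.

We first treat translations. The product $f(x+mP)\,\vartheta_i(x-mP)^D$ lies in $H^0(A,L^{2D})\otimes L_{mP}^{2D}$. It gives a section $f_1$ of $L^{2D}$ with
\[
\hgt(f_1)\le\hgt(f)+D\hgt(\vartheta_i)+2Dm^2\dd(P)=O(R^2D).
\]
As $i$ varies, these sections generate the ideal of $f(x+mP)$.

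Next we treat derivatives. Fix local parameters $u=(u_1,\dots,u_g)$ at the origin of $A$. For each such $f_1$ and each $k$, expand
\[
\frac{f_1(x+x')\,\vartheta_k(x-x')^{2D}}{\vartheta_0(x')^{4D}}=\sum_\alpha\Phi_{k,\alpha}(x)\,u(x')^\alpha,\qquad\Phi_{k,\alpha}\in H^0(A,L^{4D}).
\]
By the Leibniz rule, the $\Phi_{k,\alpha}$ with $\abs{\alpha}\le jT$ lie in the ideal generated by the derivatives of $f_1$ of order at most $jT$, and they generate it wherever $\vartheta_k\neq0$.

For each place $p$ there is a number $0<r_p\le1$, equal to $1$ for almost all $p$, such that $u$ identifies a neighbourhood of the origin with the open polydisc of radius $r_p$, and $\norm{\vartheta_0}_p\ge r_p$ on that neighbourhood. Cauchy's inequality gives
\[
\sup\norm{\Phi_{k,\alpha}}_p\le r_p^{-4D-\abs{\alpha}}\,\sup\norm{f_1}_p\,\sup\norm{\vartheta_k}_p^{2D}.
\]
Since $\abs{\alpha}\le gD$, every non-zero $\Phi_{k,\alpha}$ has height at most $\hgt(f_1)+O(D)$.
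\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Let $Z_j\subset A_{\overline F}$ be the zero set of $\cI_j$. We have $Z_0\supset\dots\supset Z_{g-1}\ni0$ and $\dim Z_0=g-1$.

Suppose first that $Z_{g-1}$ is infinite. Then $Z_j$ and $Z_{j+1}$ have the same codimension $c$ for some $j\le g-2$, and $1\le c\le g-1$. Let $V$ be a component of $Z_{j+1}$ of codimension $c$. For $0\le m\le R$, the ideal $\cI_j$ vanishes to order at least $T$ along $V+mP$, and so $V+mP$ is a component of $Z_j$. These translates are distinct. Indeed, otherwise the stabiliser of $V$ would contain a non-zero multiple of $P$, and would therefore be the whole of $A$. Lemmas \ref{lem:bezout} and \ref{lem:generate} give
\[
RT^c\le(4D)^c\deg_LA .
\]
As $T\le D$, the first inequality follows.

Now suppose that $Z_{g-1}$ is finite. Fix a normal projective model $\cX\to\bar S_{\Qbar}$ of $A$, with an ample line bundle $\cL$ extending $L$. Let $\cN$ be the pull-back to $\cX$ of a line bundle of degree one on $\bar S_{\Qbar}$. Outside a fixed finite set of places, the fibres of $\cX$ are smooth and the metric defined by $\cL$ is the canonical one. At the other places the ratio of the two metrics is bounded. Since $\cX$ is normal, a non-zero section $\Phi$ of $L^{4D}$ therefore extends to a section of $\cL^{4D}$ twisted by a divisor on the base of degree at most $\hgt(\Phi)+O(D)$.

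By Riemann-Roch on $\bar S$, we can thus scale the generators of $\cI_{g-1}$ from Lemma \ref{lem:generate} by elements of $F^\times$ so that they extend to sections of $\cH^{4D}$. Here $\cH=\cL\otimes\cN^e$ for a positive integer $e=O(R^2)$. Since $\cN\cdot\cN=0$, we have $\deg_\cH\cX=O(R^2)$.

Let $Y_m\subset\cX$ be the closure of $mP$, for $1\le m\le N$. Because $N+(g-1)R\le gN$, our sections vanish to order at least $gT-(g-1)T=T$ along $Y_m$. As $Z_{g-1}$ is finite, the $Y_m$ are distinct components of their common zero locus, of codimension $g$. Moreover
\[
\deg_\cH Y_m\ge\deg_\cL Y_m\ge\max\bigl(1,m^2\dd(P)-O(1)\bigr)\gg m^2 .
\]
Lemma \ref{lem:bezout} gives $T^gN^3\ll D^gR^2$, which is the second inequality.
\end{proof}

\section{The height gap}\label{sec:gap}

\subsection{Families with a Tate annulus}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
Suppose first that $\dd(P)=0$. By the Lang-N\'eron theorem, a multiple of $P$ comes from a $\Qbar$-point of the trace of $A$. Since $\Z P$ is dense, $A$ is isogenous to its trace and this point is not torsion. So $\hhat(P(t))$ is a positive constant for all but finitely many $t$.

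Now suppose that $\dd(P)>0$ and that $P$ has no height gap. For a large integer $n$, set
\[
\rho=n^{-4g},\quad\theta=n^{-4g-1},\quad N=n^{4g^2-1},\quad R=n^{4g^2-2g},\quad\delta=R^2 .
\]
Then $N\ge R$. We have $\delta=\rho^{-(2g-1)}\ge\rho^{-2}$, because $g\ge2$. For $n$ large we also have $\theta\log(1/\theta)\le c_4\rho$ and $gN\le c_4\rho^{-g}$.

Choose $D$ large and such that $T=\theta D/g$ is an integer. The section given by Proposition \ref{prop:aux} satisfies the hypotheses of Proposition \ref{prop:zero}. Hence one of the numbers
\[
R\,\theta^{g-1}=n^{g+1}\qquad\text{and}\qquad N^3R^{-2}\theta^g=n^{3g-3}
\]
is at most $g^gC_3$. For $n$ large this is false.
\end{proof}

\subsection{Families with a totally degenerate fibre}\label{sec:cusp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to Assumption \ref{ass}. The existence of a height gap is unaffected if we shrink $S$, pass to a finite cover, replace $P$ by a non-zero multiple, apply an isogeny, or replace $\cA$ by an abelian subscheme containing $P$. These operations also preserve the hypotheses at $s_0$. Indeed, an isogeny factor of a totally degenerate abelian variety is totally degenerate, the identity component of a semi-abelian N\'eron model commutes with base change, and a homomorphism of tori with finite kernel takes a point to a unit point if and only if it was one already. So we may assume that $\Z P$ is dense, that $g\ge2$, and that $\cA$ is principally polarised. We may also assume that $P$ specialises to a point $\alpha$ of the torus $\cG_{s_0}$, where $\cG$ is the identity component of the N\'eron model.

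Let everything be defined over a number field $K$ which splits this torus, and choose a finite place $\nu$ with $\val\alpha\neq0$. After a further cover, we may assume that $\cA$ has a level structure of level at least $3$ and prime to $\nu$.

We now construct a Tate annulus. By \cite[IV.6.7 and V.5.8]{FC}, the moduli scheme has a projective toroidal compactification over $\cO_\nu$, over which the universal family extends to a semi-abelian scheme. The image of $s_0$ extends to an $\cO_\nu$-point, which lies in an affine open subscheme. The coordinates of this open subscheme pull back to convergent power series in a local parameter $s$ at $s_0$, with integral constant terms. After rescaling $s$, they lie in $\cO_\nu[[s]]$, and the equation of the boundary becomes a unit times a monomial in $\varpi$ and $s$. Thus, on the disc $\Delta=\{\abs{s}<1\}$, the group $\cG$ comes from a semi-abelian scheme over $\cO_\nu[[s]]$. This scheme is abelian where $\varpi s\ne0$, and its closed fibre is a split torus.

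By \cite[Chapters II and III]{FC}, such a scheme is obtained from $\Gm^g$ by Mumford's construction \cite{Mum}, with periods $q_{ij}\in\cO_\nu[[s]][1/\varpi s]^\times$. In analytic terms (see also \cite{BL}), there is a homomorphism
\[
\Gm^g\times\Delta\longrightarrow\cG|_\Delta
\]
which is an isomorphism on the fibre at $s=0$, and which satisfies (1) and (2) of Definition \ref{df:tate} over the punctured disc. The matrix $\tau_1=(\ord_sq_{ij})$ is the monodromy pairing at $s_0$, so it is positive definite.

This homomorphism is \'etale along the fibre at $s=0$. Hence $P$ lifts on a smaller disc to an analytic map $z_P$ with $z_P(0)=\alpha$, and $\val z_P=\val\alpha$ there. For large $y$ we obtain
\[
\beta(y)=(y\tau_1+\tau_0)^{-1}\val\alpha,
\]
where $\tau_0$ is a constant matrix. This rational function is non-zero and tends to zero as $y\to\infty$, so it is not constant on any interval. Theorem \ref{thm:annulus} now applies to any annulus around $s_0$ in the smaller disc.
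\end{proof}

\section{A worked example}\label{sec:example}

\begin{df}\label{df:pencil}
Let $g\ge2$. Let $a_0,a_1,\dots,a_g$ be non-zero rational numbers with distinct squares. Let $r\in\Qbar[x]$ have degree at most $2g$, with no zero among $0,a_1^2,\dots,a_g^2$. We write $C_t$ for the curve with affine equation
\[
y^2=x\prod_{i=1}^g(x-a_i^2)^2+t\,r(x),
\]
completed by a smooth point $\infty$. For all but finitely many $t\in\Qbar$ it is a smooth hyperelliptic curve of genus $g$. Let $Q_t$ be a point of $C_t$ with $x=a_0^2$.
\end{df}

The two choices of $Q_t$ give opposite classes $[Q_t-\infty]$ in the Jacobian, so they have the same N\'eron-Tate height.

\begin{proposition}\label{prop:pencil}
Suppose that two of the numbers
\[
\alpha_i=\frac{a_0-a_i}{a_0+a_i}\qquad(1\le i\le g)
\]
are multiplicatively independent. Then there is an $\epsilon>0$ such that $\hhat([Q_t-\infty])\ge\epsilon$ for all but finitely many $t\in\Qbar$.
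\end{proposition}

\begin{proof}
On a cover of the $t$-line of degree at most two, the classes $[Q_t-\infty]$ form a section $P$ of the relative Jacobian. Choose a point $s_0$ above $t=0$. The curve $C_0$ is irreducible with $g$ nodes. It is normalised by
\[
x=z^2,\qquad y=z\prod_{i=1}^g(z^2-a_i^2),
\]
and the nodes identify $z=a_i$ with $z=-a_i$. The relative $\operatorname{Pic}^0$ is therefore semi-abelian near $s_0$, with fibre $\Gm^g$, so the Jacobian is totally degenerate.

We may take $Q_0$ to be the point $z=a_0$. On the normalisation, $Q_0-\infty$ is the divisor of $z-a_0$. Taking the ratio of the values of this function on the two branches at each node, we find $P(s_0)=(\alpha_1,\dots,\alpha_g)$. These numbers are rational and not all $\pm1$, so $P$ is not a unit at $s_0$.

If a non-zero multiple of $P$ lay in an abelian subvariety of dimension at most one, then a power of $P(s_0)$ would lie in a subtorus of dimension at most one. Any two of the $\alpha_i$ would then be multiplicatively dependent. So Theorem \ref{thm:main} applies.
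\end{proof}

\begin{theorem}
For each $g\ge2$ there is an $\epsilon_g>0$ with the following property. For all but finitely many $t\in\Qbar$, the points $Q$ with $x=(g+1)^2$ on the curve
\[
y^2=x(x-1)^2(x-4)^2\cdots(x-g^2)^2+t
\]
satisfy $\hhat([Q-\infty])\ge\epsilon_g$.
\end{theorem}

\begin{proof}
Take $a_0=g+1$, $a_i=i$ and $r=1$ in Proposition \ref{prop:pencil}. Then $\alpha_{g-1}=1/g$ and $\alpha_g=1/(2g+1)$. These are multiplicatively independent, since $g$ and $2g+1$ are coprime and greater than $1$.
\end{proof}

\begin{remark}
For a general $r$ in Definition \ref{df:pencil}, the Galois group over $\Qbar(t)$ of the right hand side contains the alternating group of degree $2g+1$. By Zarhin's theorem \cite{Zar}, the geometric generic Jacobian then has endomorphism ring $\Z$. These pencils are thus instances of Zhang's conjecture as originally stated, and are not covered by the results for constant families or for products of elliptic schemes.
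\end{remark}

\begin{thebibliography}{DGH22}

\bibitem[BL91]{BL}
{\scshape Bosch, S.; L\"utkebohmert, W.}
Degenerating abelian varieties.
{\em Topology} {\bf 30} (1991), 653--698.

\bibitem[Bos96]{Bos}
{\scshape Bost, J.-B.}
P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres (d'apr\`es D. Masser et G. W\"ustholz).
{\em Ast\'erisque} {\bf 237} (1996), 115--161.

\bibitem[CL11]{CL}
{\scshape Chambert-Loir, A.}
Heights and measures on analytic spaces. A survey of recent results, and some remarks.
In {\em Motivic integration and its interactions with model theory and non-Archimedean geometry, Volume II}, Cambridge University Press (2011), 1--50.

\bibitem[DP02]{DP}
{\scshape David, S.; Philippon, P.}
Minorations des hauteurs normalis\'ees des sous-vari\'et\'es de vari\'et\'es ab\'eliennes II.
{\em Comment. Math. Helv.} {\bf 77} (2002), 639--700.

\bibitem[DM20]{DM}
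{\scshape DeMarco, L.; Mavraki, N. M.}
Variation of canonical height and equidistribution.
{\em Amer. J. Math.} {\bf 142} (2020), 443--473.

\bibitem[DGH22]{DGH}
{\scshape Dimitrov, V.; Gao, Z.; Habegger, P.}
A consequence of the relative Bogomolov conjecture.
{\em J. Number Theory} {\bf 230} (2022), 146--160.

\bibitem[Fal83]{Fal83}
{\scshape Faltings, G.}
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
{\em Invent. Math.} {\bf 73} (1983), 349--366.

\bibitem[Fal91]{Fal91}
{\scshape Faltings, G.}
Diophantine approximation on abelian varieties.
{\em Ann. of Math.} {\bf 133} (1991), 549--576.

\bibitem[FC90]{FC}
{\scshape Faltings, G.; Chai, C.-L.}
{\em Degeneration of abelian varieties}.
Springer (1990).

\bibitem[Ful98]{Ful}
{\scshape Fulton, W.}
{\em Intersection theory}, second edition.
Springer (1998).

\bibitem[GG26]{GG}
{\scshape Gao, Z.; Gu, K.}
Uniformity in rational torsion and small points on abelian varieties.
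arXiv:2608.22285 (2026).

\bibitem[GH23]{GH}
{\scshape Gao, Z.; Habegger, P.}
The relative Manin-Mumford conjecture.
arXiv:2303.05045 (2023).

\bibitem[Gau06]{Gau06}
{\scshape Gaudron, \'E.}
Formes lin\'eaires de logarithmes effectives sur les vari\'et\'es ab\'eliennes.
{\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 39} (2006), 699--773.

\bibitem[Gau08]{Gau08}
{\scshape Gaudron, \'E.}
Pentes des fibr\'es vectoriels ad\'eliques sur un corps global.
{\em Rend. Semin. Mat. Univ. Padova} {\bf 119} (2008), 21--95.

\bibitem[Gub07]{Gub}
{\scshape Gubler, W.}
The Bogomolov conjecture for totally degenerate abelian varieties.
{\em Invent. Math.} {\bf 169} (2007), 377--400.

\bibitem[HS88]{HS}
{\scshape Hindry, M.; Silverman, J. H.}
The canonical height and integral points on elliptic curves.
{\em Invent. Math.} {\bf 93} (1988), 419--450.

\bibitem[Hol12]{Hol}
{\scshape Holmes, D.}
An Arakelov-theoretic approach to na\"ive heights on hyperelliptic Jacobians.
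arXiv:1207.5948 (2012).

\bibitem[K\"uh21]{Kuh}
{\scshape K\"uhne, L.}
The relative Bogomolov conjecture for fibered products of elliptic curves.
arXiv:2103.06203 (2021).

\bibitem[LT25]{LT}
{\scshape Laga, J.; Thorne, J. A.}
Kummers, spinors, and heights.
arXiv:2507.06865 (2025).

\bibitem[LY26]{LY}
{\scshape Looper, N.; Yap, J. W.}
Uniform boundedness of small points on abelian varieties over function fields.
arXiv:2603.23396 (2026).

\bibitem[MZ20]{MZ}
{\scshape Masser, D.; Zannier, U.}
Torsion points, Pell's equation, and integration in elementary terms.
{\em Acta Math.} {\bf 225} (2020), 227--313.

\bibitem[Mum72]{Mum}
{\scshape Mumford, D.}
An analytic construction of degenerating abelian varieties over complete rings.
{\em Compositio Math.} {\bf 24} (1972), 239--272.

\bibitem[Phi86]{Phi}
{\scshape Philippon, P.}
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
{\em Bull. Soc. Math. France} {\bf 114} (1986), 355--383.

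\bibitem[Sil83]{Sil}
{\scshape Silverman, J. H.}
Heights and the specialization map for families of abelian varieties.
{\em J. Reine Angew. Math.} {\bf 342} (1983), 197--211.

\bibitem[Ull98]{Ull}
{\scshape Ullmo, E.}
Positivit\'e et discr\'etion des points alg\'ebriques des courbes.
{\em Ann. of Math.} {\bf 147} (1998), 167--179.

\bibitem[YZ26]{YZ}
{\scshape Yuan, X.; Zhang, S.-W.}
{\em Adelic line bundles on quasi-projective varieties}.
Annals of Mathematics Studies, Princeton University Press (2026). arXiv:2105.13587.

\bibitem[Zar00]{Zar}
{\scshape Zarhin, Yu. G.}
Hyperelliptic Jacobians without complex multiplication.
{\em Math. Res. Lett.} {\bf 7} (2000), 123--132.

\bibitem[Zha98a]{Zha}
{\scshape Zhang, S.-W.}
Equidistribution of small points on abelian varieties.
{\em Ann. of Math.} {\bf 147} (1998), 159--165.

\bibitem[Zha98b]{ZhaICM}
{\scshape Zhang, S.-W.}
Small points and Arakelov theory.
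{\em Proceedings of the International Congress of Mathematicians (Berlin, 1998)}, Vol. II, 217--225.

\end{thebibliography}

\end{document}
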